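\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\G}{\mathbb G}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\dCN}{d_{\rm CN}}

\title{Critical random-cluster models on non-periodic isoradial graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the random-cluster model with $1\le q\le4$ has the box crossing property on every isoradial graph with bounded angles, and deduce that the isoradial weights are critical on all such graphs. Neither periodicity nor the square-grid property is assumed, so the result is new already for Bernoulli percolation. We also prove that the large loops of the model have the same law as on the square lattice for Penrose tilings and, more generally, for every rhombic tiling with a non-degenerate slope.
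\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

The large-scale behaviour of a critical planar model should not depend on the lattice. Isoradial graphs are a natural place to test this prediction. Each of them carries canonical weights, which go back to Baxter \cite{Bax78} and are compatible with the star-triangle transformation. These weights are expected to be critical on every isoradial graph (see \cite{Ken04} for percolation), and to give the same scaling limit on all of them.

For the FK-Ising model on graphs with bounded angles, universality was proved by Chelkak and Smirnov \cite{CS12} using discrete holomorphicity. For $q\ge4$, criticality was studied in \cite{BDS15} using parafermionic observables. For the other values of $q\in[1,4]$, the known results come from transforming the graph into a square lattice, and they need some global regularity.

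Grimmett and Manolescu \cite{GM14} proved box crossing estimates and criticality for Bernoulli percolation under two assumptions: bounded angles and the \emph{square-grid property}. The latter asks for two families of non-crossing tracks, with bounded gaps, each crossed by all the remaining tracks. It fails for instance for a uniformly random lozenge tiling of the plane, and whether it is needed was left open. Duminil-Copin, Li and Manolescu \cite{DLM18} extended the method to the random-cluster model, with theorems stated for doubly periodic graphs.

These works transport bounds on crossing probabilities. Duminil-Copin, Kozlowski, Krachun, Manolescu and Oulamara \cite{DKKMO} went much further. They deformed one rectangular lattice into another by star-triangle transformations and followed the large loops along the way. This gave universality among rectangular lattices and rotational invariance. Hansen and Manolescu \cite{HM25} then obtained universality for doubly periodic graphs.

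We apply the same principle to graphs with no periodicity. Such a graph has no global family of tracks to exchange, so we never transform it as a whole. We rearrange either a single band, after lengthening it artificially, or many small domains at once.

\subsection{Definitions: isoradial graphs and large-scale topology}

A \emph{rhombic tiling} is an edge-to-edge tiling of the plane by rhombi of side $1$. Colour its vertices alternately \emph{primal} and \emph{dual}. The \emph{isoradial graph} $\G$ consists of the primal vertices and of the diagonals joining them, one in each rhombus. It has \emph{$\ep$-bounded angles} if all angles of all rhombi lie in $[\ep,\pi-\ep]$.

Fix $q\in[1,4]$ and let $\mu=\frac1\pi\arccos(\sqrt q/2)$. If the rhombus of the edge $e$ has angle $\theta_e$ at its dual corners, set
\[
y_e=\sqrt q\,\frac{\sin(\mu(\pi-\theta_e))}{\sin(\mu\theta_e)}\quad(q<4),\qquad y_e=\frac{2(\pi-\theta_e)}{\theta_e}\quad(q=4).
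\]
Let $D$ be a finite union of rhombi and $\xi$ a partition of its primal boundary vertices. The random-cluster measure on the edges of $D$ is
\[
\phi_D^\xi[\omega]\ \propto\ q^{k(\omega^\xi)}\prod_{e\text{ open}}y_e ,
\]
where $k(\omega^\xi)$ counts the clusters once the vertices in each class of $\xi$ are identified. Free and wired boundary conditions are denoted $0$ and $1$. For a bounded set $U\subset\R^2$, $\phi_U^\xi$ is the measure on the rhombi meeting $U$. Edges are viewed as segments, and $B(x,r)$ is the Euclidean disc.

The interfaces between primal and dual clusters form loops. A loop has one of two \emph{types}, according to whether it is the outer boundary of a primal or of a dual cluster. The distance between two loops is the uniform distance, minimised over parametrisations. Two configurations are \emph{$\eta$-close} if every loop of either one that lies in $B(0,1/\eta)$ is within distance $\eta$ of a loop of the same type in the other. Following \cite{CN06,DKKMO}, let $\dCN(\phi,\phi')$ be the infimum of those $\eta$ for which some coupling of $\phi$ and $\phi'$ is $\eta$-close with probability at least $1-\eta$.

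\subsection{Box crossing property on isoradial graphs}

Our first result is the following.

\begin{theorem}[Box crossing property]\label{thm:RSW}
Fix $q\in[1,4]$ and $\ep,\rho,\eta>0$. There exist $c,n_0>0$ with the following property. Let $\G$ be any isoradial graph with $\ep$-bounded angles and let $n\ge n_0$. Let $R$ be a $\rho n\times n$ rectangle in any position, and $R^+$ its $\eta n$-neighbourhood. Then, for all boundary conditions $\xi$,
\[
c\le\phi^\xi_{R^+}\big[\text{an open path in $R$ joins its two sides of length $n$}\big]\le1-c .
\]
\end{theorem}

\begin{corollary}[Criticality]\label{cor:crit}
Fix $q\in[1,4]$ and an isoradial graph $\G$ with bounded angles.
\begin{itemize}
\item[(i)] There is a unique infinite-volume measure $\phi_\G$. For some $c,C>0$, every vertex $x$ and all large $n$,
\[
n^{-C}\le\phi_\G[x\longleftrightarrow\partial B(x,n)]\le n^{-c}.
\]
\item[(ii)] Multiply all the weights $y_e$ by $\beta>0$. The wired infinite-volume measure has almost surely an infinite cluster if $\beta>1$, and almost surely none if $\beta\le1$.
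\end{itemize}
\end{corollary}

By the Edwards--Sokal coupling, the Potts model with at most four colours on any such graph is critical at the isoradial couplings, and its critical magnetisation vanishes.

\subsection{Universality on quasi-periodic and random tilings}

Suppose that all sides of rhombi are among the vectors $\pm e_1,\dots,\pm e_d$, where $0\le\arg e_1<\dots<\arg e_d<\pi$, and that the origin is a primal vertex. Counting the signed steps of each kind along a path from the origin assigns to every vertex $z$ its \emph{lift} $h(z)\in\Z^d$, with $z=\sum_jh_j(z)e_j$.

\begin{definition}
The tiling has a \emph{non-degenerate slope} if there exist $v_1,\dots,v_d\in\R^2$ with $\det(v_i,v_j)>0$ for $i<j$ such that, for every $j$,
\[
h_j(z)=\langle z,v_j\rangle+o(|z|)\qquad\text{as }|z|\to\infty .
\]
\end{definition}

Penrose rhombus tilings satisfy this with $d=5$, $v_j=\frac25e_j$ and a bounded error \cite{dB81}. So do the Ammann--Beenker tilings. If the law of a random tiling is invariant and ergodic under translations, then the slope exists almost surely, since $h$ is Lipschitz with stationary increments. The number $\det(v_i,v_j)$ is the density of rhombi with sides $e_i,e_j$, so the slope is non-degenerate as soon as every shape occurs. This includes uniformly random lozenge tilings in the liquid phase.

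Write $\mathbb L$ for the isoradial square lattice whose rhombi are squares, and $\phi_{\delta\G}$ for the measure $\phi_\G$ rescaled by $\delta$.

\begin{theorem}[Universality]\label{thm:univ}
Fix $q\in[1,4]$. If $\G$ comes from a tiling with a non-degenerate slope, then
\[
\dCN(\phi_{\delta\G},\phi_{\delta\mathbb L})\xrightarrow[\delta\to0]{}0 .
\]
\end{theorem}

Thus $\G$ and $\mathbb L$ have the same subsequential scaling limits. Combined with the main theorem of \cite{DKKMO}, this gives the following.

\begin{corollary}[Rotational invariance]
For $\G$ as above, and in particular for a Penrose tiling, $\dCN(\phi_{\delta\G},\phi_{e^{i\alpha}\delta\G})\to0$ as $\delta\to0$, for every angle $\alpha$.
\end{corollary}

\begin{remark}
Two questions remain outside this paper. We do not remove the bound on the angles from Theorem~\ref{thm:RSW}, and we do not prove universality for tilings without a non-degenerate slope.
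\end{remark}

\paragraph{Ideas of the proofs.}
Two distant balls are always separated by many tracks of nearly the same direction. To prove Theorem~\ref{thm:RSW}, it is enough to find an open path along the band they span. The other tracks of the band need not cross them, so we add artificial rhombi at both ends until they do. Track exchanges then gather the chosen tracks into a piece of square lattice. For $q>1$ the added rhombi wire the ends of the band. We remove this effect by choosing a sub-band that is thin at many scales, and cutting it with dual paths obtained by the same argument.

For Theorem~\ref{thm:univ}, we choose a doubly periodic tiling of nearly the same slope. We pass from one tiling to the other in four rounds, each of which rearranges disjoint small domains. Large loops are then displaced by at most four times the size of these domains.

\subsection*{Structure of the paper}
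Section~\ref{sec:prelim} gathers facts on tracks and the star-triangle transformation, and states the two earlier theorems on which we build. Theorems~\ref{thm:RSW} and~\ref{thm:univ} are proved in Sections~\ref{sec:RSW} and~\ref{sec:univ}. Section~\ref{sec:cons} contains the proof of Corollary~\ref{cor:crit}.

\section{Preliminaries}\label{sec:prelim}

Constants may depend on $q$ and $\ep$, but not otherwise on the graph, unless stated.

\subsection{Tracks and bundles}

A \emph{track} is a bi-infinite sequence of rhombi glued along parallel sides, called its \emph{rungs}. Its \emph{direction} is that of the rungs, modulo $\pi$. The remaining sides of its rhombi form two paths, the \emph{sides} of the track. We use the following standard facts; see \cite{KS05,Ken02,BMS05} for the first two.
\begin{itemize}
\item[(T1)] A track does not cross itself, and two tracks cross at most once.
\item[(T2)] Any two vertices are joined by a path of the tiling which crosses no track twice and whose steps all lie in an open half-plane. This also holds for tilings of a convex polygon.
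\item[(T3)] With $\ep$-bounded angles, tracks whose directions differ by less than $\ep$ do not cross. The sides of a track are Lipschitz graphs over the line orthogonal to its rungs. A disc of radius $r\ge1$ meets at most $C_0r$ tracks.
\end{itemize}
For the last claim, each track meeting $B(x,r)$ has at least $r/2$ rhombi in $B(x,6r)$. That disc contains $O(r^2)$ rhombi, each belonging to two tracks.

Let $\mathcal I$ be a closed interval of directions of length $\ep/4$. Rotate the plane so that its centre is vertical. By (T3), the tracks with direction in $\mathcal I$ do not cross each other, and their sides are Lipschitz graphs over the horizontal axis. They are therefore ordered from bottom to top. A \emph{bundle} is a family $t_1,\dots,t_m$, with $m\ge2$, of consecutive tracks for this order. Its \emph{band} is the closed region between the lower side of $t_1$ and the upper side of $t_m$.

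\begin{lemma}\label{lem:bundle}
There exist $\kappa\in(0,1/4)$ and $c_1,r_0>0$ such that, whenever $|x-y|=r\ge r_0$, some bundle of at least $c_1r$ tracks has a band which avoids and separates $B(x,\kappa r)$ and $B(y,\kappa r)$.
\end{lemma}

\begin{proof}
Choose vertices within distance $1$ of $x$ and $y$. By (T2), at least $r-2$ tracks separate them. By (T3), at most $2C_0\kappa r$ tracks meet one of the two discs. For $\kappa$ small and $r$ large, at least $r/2$ tracks thus avoid and separate the discs. A fixed proportion of them have their directions in one interval of length $\ep/4$. Take the bundle spanned by the two extreme ones.
\end{proof}

\subsection{Elementary properties of the random-cluster model}

We use the FKG inequality, the comparison between boundary conditions, the spatial Markov property and finite energy; see \cite{Gri06}. In particular, $\phi^0_D[A]$ increases with $D$ for an increasing event $A$. The dual model is the random-cluster model on the same tiling with the two colours exchanged. Hence every statement below about open paths also holds for dual paths.

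\subsection{The star-triangle transformation}

Three rhombi around a vertex of degree three form a hexagon, which has exactly one other tiling. Passing from one to the other is a \emph{flip}, and acts on $\G$ as a star-triangle transformation. The measures before and after a flip, with the same boundary conditions, can be coupled so that the configurations agree outside the hexagon and connect its three primal corners in the same way inside it. See \cite{DLM18} or \cite[Section~2.6]{DKKMO}. This holds in any finite planar graph containing the hexagon.

\begin{lemma}\label{lem:retile}
Let $D$ be a Jordan domain inside a finite union of rhombi, and replace the tiling of $D$ by another one. For any boundary conditions, the two measures can be coupled so that the configurations agree outside $D$ and the loops not contained in $D$ are in bijection. Corresponding loops have the same type and are at distance at most $\operatorname{diam}D$.
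\end{lemma}

\begin{proof}
By Kenyon's theorem \cite{Ken93}, the two tilings of $D$ are related by flips. Composing the couplings above, we obtain configurations which agree outside $D$ and connect the primal vertices of $\partial D$ in the same way inside $D$. These connections determine how the arcs of loops in $D$ pair the midpoints of the edges of $\partial D$. Two non-crossing systems of arcs with the same pairing differ by a homeomorphism of $D$ fixing $\partial D$, which gives the bijection.
\end{proof}

\subsection{Square lattices and periodic graphs}

An \emph{isoradial square lattice} is an isoradial graph whose tracks form two families, where two tracks cross if and only if they belong to different families. The directions within a family need not be constant or periodic.

\begin{theorem}[\cite{GM14} for $q=1$; {\cite[Section~3]{DLM18}}]\label{thm:square}
Fix $q\in[1,4]$ and an isoradial square lattice with bounded angles. There is $c>0$ such that, for all $x$ and all large $r$,
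\[
\phi^0_{B(x,3r)}\big[\text{an open circuit in $B(x,2r)$ surrounds $B(x,r)$}\big]\ge c .
\]
\end{theorem}

The constants are uniform when the directions of the two families range over two fixed disjoint closed intervals. Indeed, apply the theorem to one lattice whose two sequences of directions contain every finite word in a countable dense set of directions, and use continuity of finite-volume probabilities in the weights.

The second input is the theorem of Hansen and Manolescu. We use it in the form reported in \cite[Section~1.4]{DKKMO}, and only in Section~\ref{sec:univ}.

\begin{theorem}[\cite{DKKMO,HM25}]\label{thm:periodic}
Fix $q\in[1,4]$ and a doubly periodic isoradial graph $\G'$. Then $\dCN(\phi_{\delta\G'},\phi_{\delta\mathbb L})\to0$ as $\delta\to0$.
\end{theorem}

\section{Box crossing property: proof of Theorem~\ref{thm:RSW}}\label{sec:RSW}

\subsection{Setting of the proof}

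Fix a bundle $t_1,\dots,t_m$, whose tracks we call \emph{rows}. Rotate the plane so that their rungs, oriented upwards, have arguments in $\mathcal I=[\frac\pi2-\frac\ep8,\frac\pi2+\frac\ep8]$. In this section ``rung'' always means rung of a row, and ``edge'' in a path or chain means side of a rhombus.

Every edge of the band that is not a rung has its direction outside $\mathcal I$. Orient it to the right, so that its argument lies in $(-\frac\pi2+\frac\ep8,\frac\pi2-\frac\ep8)$. A \emph{chain} is a path made of such edges, traversed along their orientation. The sides of the rows are chains. A rhombus of the band that belongs to no row is called \emph{free}. Its boundary consists of a lower and an upper chain, of two edges each.

\begin{lemma}\label{lem:peel}
Suppose that a non-empty finite family of free rhombi fills the region between two chains with the same endpoints. Then some rhombus has both of its lower edges on the lower chain, and some rhombus has both of its upper edges on the upper chain.
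\end{lemma}

\begin{proof}
Consider a stretch on which the two chains meet only at its endpoints. Each edge of the lower chain is there the left lower edge or the right lower edge of a rhombus. The first is a left one and the last is a right one. So some left edge is followed by a right edge. Both rhombi have their lower corner at the common vertex, and both contain the upward vertical direction at that vertex. They therefore coincide. The second claim is symmetric.
\end{proof}

Let $s,s'$ be two tracks which cross both $t_1$ and $t_m$ and are disjoint within the band, with $s$ on the left. The part of the band between $s$ and $s'$, these two included, is a \emph{parallelogram} $P$. Its \emph{ends} are its left and right boundary paths. Its \emph{middle chain} is the lower side of $t_{k+1}$ in $P$, where $k=\lfloor m/2\rfloor$.

A \emph{cut} of $P$ is either an end, or a vertical segment which crosses the band and is contained in $P$. Each cut meets the middle chain exactly once. Write $\phi_P^*$ for the measure in which each end is wired, the two ends are not wired to each other, and the rest of the boundary is free.

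\subsection{Crossing a parallelogram with wired ends}

The next estimate does not depend on how far the ends are from the cuts.

\begin{proposition}\label{prop:wired}
For every $\delta>0$ there exist $c,n_0>0$ such that the following holds for $n\ge n_0$. Let $P$ be a parallelogram with at least $\delta n$ rows. Let $\gamma,\gamma'$ be disjoint cuts with at most $n/\delta$ edges of the middle chain between them. Then
\[
\phi^*_P[\gamma\longleftrightarrow\gamma'\text{ in }P]\ge c .
\]
\end{proposition}

\begin{proof}
Say that $\gamma$ is on the left of $\gamma'$. We enlarge $P$, rearrange the enlarged domain, and apply Theorem~\ref{thm:square}.

\medskip\noindent\emph{Step 1: enlarging $P$.}
Glue to the left end of $P$, side by side, $\lceil\delta n\rceil$ translated copies of the portion of $s$ in $P$. Do the same on the right with $s'$. The new left end is a translate of the old one.

Traverse the left end upwards. Let $\varphi\in(-\frac\pi2,\frac\pi2)$ be an argument of the direction of $s$. Since the left end is a translate of a piece of a side of $s$, all its steps have arguments in $(\varphi,\varphi+\pi)$. They are of three kinds, listed by increasing argument: \emph{forward} steps, which follow the orientation of their edge, rungs, and \emph{backward} steps.

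If a step is followed by a step of a later kind, the path turns left by an angle in $(0,\pi)$. Glue on its left the rhombus spanned by the two steps. This exchanges them. Repeat as long as possible. In the end, the backward steps come first, then the $m$ rungs in their original order, then the forward steps. Perform the symmetric operation on the right end.

Call the result $\widehat P$. We regard it as a surface glued from rhombi. Some of the added rhombi may be very thin, and this will not matter.

Each row now runs across $\widehat P$. Consecutive rows share a vertex at their left extremities and at their right extremities, because the rungs are consecutive on both ends. Hence the gap between two consecutive rows is a region as in Lemma~\ref{lem:peel}, possibly empty.

Let $\lambda$ be the lower side of the extended row $t_{k+1}$. Let $\lambda_0\subset\lambda$ consist of the middle chain of $P$ and of the edges contributed by the copies of $s$ and $s'$. Let $I$ and $J$ be the sub-chains of $\lambda_0$ formed by the $\lceil\delta n\rceil$ edges just left of $\gamma$ and just right of $\gamma'$, respectively.

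The cuts separate $\widehat P$, so any path from $I$ to $J$ contains a path from $\gamma$ to $\gamma'$ in $P$. Moreover, each of the two added pieces touches $P$ only along one end. The comparison between boundary conditions gives
\begin{equation}\label{eq:enlarge}
\phi_P^*[\gamma\longleftrightarrow\gamma'\text{ in }P]\ \ge\ \phi^0_{\widehat P}[I\longleftrightarrow J].
\end{equation}

\medskip\noindent\emph{Step 2: exchanging tracks.}
Suppose the gap between $t_{k+1}$ and $t_{k+2}$ is not empty. By Lemma~\ref{lem:peel}, one of its rhombi has both upper edges on $t_{k+2}$. Together with the two rhombi of $t_{k+2}$ above it, it forms a hexagon. Flipping this hexagon moves the free rhombus above $t_{k+2}$. Empty the gap in this way, then empty the next one, and continue until all free rhombi above $\lambda$ lie above $t_m$. In the same way, move all free rhombi below $\lambda$ to below $t_1$.

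No flip has its centre on $\lambda$ or on the boundary of $\widehat P$. So the right-hand side of \eqref{eq:enlarge} is unchanged.

The rows are now stacked on both sides of $\lambda$, and the sides of each are translates of $\lambda$. Let $S$ be the part of this stack lying over and under $\lambda_0$. It is a piece of an isoradial square lattice, and
\begin{equation}\label{eq:stack}
\phi^0_{\widehat P}[I\longleftrightarrow J]\ \ge\ \phi_S^0[I\longleftrightarrow J].
\end{equation}

\medskip\noindent\emph{Step 3: crossing the stack.}
Every edge of $\lambda_0$ is parallel to a side of a rhombus of $t_{k+1}$ in the original tiling, and is not a rung. It therefore makes an angle at least $\ep$ with the rungs of $t_{k+1}$, and its argument lies in $[-\frac\pi2+\frac{7\ep}8,\frac\pi2-\frac{7\ep}8]$. Thus $S$ contains none of the thin rhombi, and Theorem~\ref{thm:square} applies to it with uniform constants.

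Let $r=\delta'n$, with $\delta'$ small in terms of $\delta$ and $\ep$. By (T3), $S$ contains the $3r$-neighbourhood of the part of $\lambda_0$ between the midpoints of $I$ and $J$. Choose points $x_0,\dots,x_\ell$ on that part, at consecutive distances $3r/2$, where $x_0$ is the midpoint of $I$ and $x_\ell$ is within $3r/2$ of the midpoint of $J$. Since $\lambda_0$ is a Lipschitz graph, we may take $\ell$ bounded in terms of $\delta$ and $\ep$.

By Theorem~\ref{thm:square} and FKG, with probability bounded below, each annulus $B(x_i,2r)\setminus B(x_i,r)$ contains an open circuit surrounding its inner disc. Consecutive circuits intersect. The first meets $\lambda_0$ at a vertex of $I$, and the last at a vertex of $J$. Hence $\phi_S^0[I\leftrightarrow J]\ge c$. We conclude by \eqref{eq:enlarge} and \eqref{eq:stack}.
\end{proof}

\subsection{Removing the wiring}

\begin{proposition}\label{prop:block}
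There exist $L,c,r_0>0$ such that, whenever $|x-y|=r\ge r_0$,
\[
\phi^0_{B(x,Lr)}\big[\text{no dual path in $B(x,2r)$ joins $B(x,\kappa r)$ to $B(y,\kappa r)$}\big]\ge c .
\]
\end{proposition}

\begin{proof}
Take the bundle given by Lemma~\ref{lem:bundle}. Place the origin at $x$ and rotate the plane as above. The two sides of the band meet $B(0,r)$ and are Lipschitz graphs. Hence, for $|a|\ge r$, its vertical section at abscissa $a$ has length at most $C_1|a|$.

\medskip\noindent\emph{Step 1: a thin sub-band.}
Let $M=\lceil12C_1/\kappa\rceil$. Split the bundle into $M$ consecutive bundles, each with at least $c_1r/(2M)$ tracks. Call one of their bands \emph{thin at scale $R$} if its sections at the four abscissas $\pm R,\pm2R$ all have length at most $\kappa R$. The bands have disjoint interiors, so for $R\ge r$ these $4M$ sections have total length at most $6C_1R$. At least half of the bands are therefore thin at scale $R$.

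Let $K$ be a large integer, to be chosen later. By averaging, one band $\mathcal B$ is thin at $K$ or more of the scales $4^jr$, $1\le j\le2K$. Call these scales $R_1<\dots<R_K$, discarding any others. Let $t,t'$ be the two extreme rows of $\mathcal B$.

\medskip\noindent\emph{Step 2: transversal bundles.}
Let $R=R_i$, and let $z,z'$ be the midpoints of the sections of $\mathcal B$ at abscissas $R$ and $2R$. Then $|z-z'|\ge R$, and the two sections lie in the discs of radius $\kappa|z-z'|$ around $z$ and $z'$. Lemma~\ref{lem:bundle} gives a bundle of at least $c_1R$ tracks which avoid and separate these sections.

Each of these tracks meets the part of $\mathcal B$ between the sections. It must leave this part in both directions, and it can only do so by crossing $t$ or $t'$. By (T1), it crosses each of them exactly once.

The intersection $Q_i^+$ of $\mathcal B$ with the new band is thus a parallelogram for the new bundle. Its ends lie on the boundary of $\mathcal B$. It lies between the abscissas $R$ and $2R$, so its diameter is $O(R)$ and its middle chain has $O(R)$ edges. Define $Q_i^-$ similarly on the negative side.

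Let $P$ be the parallelogram in $\mathcal B$ delimited by a row of $Q_K^-$ and a row of $Q_K^+$.

\medskip\noindent\emph{Step 3: dual cuts.}
Let $i<K$ and $Q=Q_i^\pm$. Under $\phi_P^*$, condition on all edges outside $Q$. The ends of $Q$ lie on the free part of the boundary of $P$. The induced boundary conditions are therefore dominated by those in which the two other boundary arcs of $Q$ are wired together.

The dual of these boundary conditions wires each end of $Q$ separately and is free elsewhere. So Proposition~\ref{prop:wired} applies to the dual model, with the ends of $Q$ as cuts. With conditional probability at least $c_2>0$, a dual path crosses $\mathcal B$ inside $Q$. The constant $c_2$ does not depend on $K$.

Let $\mathcal B_0$ be the part of $\mathcal B$ between the abscissas $-2r$ and $2r$. Let $F$ be the event that the open cluster of the ends of $P$ touches a rhombus meeting $\mathcal B_0$. The parallelograms $Q_i^\pm$ are disjoint, so
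\[
\phi^*_P[F]\le2(1-c_2)^{K-1}.
\]

\medskip\noindent\emph{Step 4: conclusion.}
Let $A$ be the event that an open path crosses $\mathcal B_0$ from left to right. By Proposition~\ref{prop:wired}, $\phi_P^*[A]\ge c_3>0$. Since $M$ does not depend on $K$, neither does $c_3$.

Reveal the open cluster of the ends of $P$. If $F$ fails, the unexplored part contains $\mathcal B_0$ and has free boundary conditions. Hence
\[
\phi^0_P[A]\ \ge\ \phi^*_P[A]-\phi^*_P[F]\ \ge\ c_3-2(1-c_2)^{K-1}.
\]
Fix $K$ so that the right-hand side is at least $c_3/2$. Then $P\subset B(x,Lr)$ for a constant $L\ge2$, and $\phi^0_{B(x,Lr)}[A]\ge c_3/2$.

One of the discs $B(x,\kappa r)$ and $B(y,\kappa r)$ lies above $\mathcal B$ and the other below. On $A$, no dual path joins them inside $B(x,2r)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:RSW}}

Let $E_x$ be the increasing event that no dual path joins $B(x,\kappa r)$ to $\partial B(x,r)$. Cover $\partial B(x,r)$ by a bounded number of discs of radius $\kappa r$ centred on it. Proposition~\ref{prop:block} and FKG give $\phi^0_{B(x,Lr)}[E_x]\ge c$.

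Take $r=\min(\eta,1)\,n/(4L)$. Cover the $2$-neighbourhood of $R$ by a bounded number of discs $B(x,\kappa r)$ with $B(x,Lr)\subset R^+$. By FKG and the comparison between boundary conditions, all the events $E_x$ occur with $\phi_{R^+}^\xi$-probability bounded below.

If $R$ is not crossed, planar duality gives a dual path of diameter at least $n-4$ within distance $2$ of $R$. This contradicts one of the events $E_x$, and proves the lower bound. The upper bound is the lower bound for a dual crossing of $R$ in the other direction. \qed

\medskip
We record a standard consequence. For $r_0\le r\le R$, any event $A$ depending on $B(0,r)$ and any boundary conditions $\xi,\xi'$,
\begin{equation}\label{eq:mix}
\big|\phi^\xi_{B(0,R)}[A]-\phi^{\xi'}_{B(0,R)}[A]\big|\le C(r/R)^c .
\end{equation}
Indeed, by Theorem~\ref{thm:RSW}, each dyadic annulus contains a dual circuit with probability bounded below, whatever happens outside it. Couple a measure monotonically with the wired one by exploring the cluster of the boundary in the latter. The two configurations then agree inside any dual circuit of the wired one. In particular, the infinite-volume measure is unique.

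\section{Universality: proof of Theorem~\ref{thm:univ}}\label{sec:univ}

In this section all tilings have sides $\pm e_1,\dots,\pm e_d$, so their angles are uniformly bounded. Constants may depend on the vectors $e_j$ and $v_j$. Each tiling comes with a lift, and a vertex is primal when the coordinates of its lift have even sum. By (T2) and (T3), lifts are Lipschitz with a uniform constant.

For $a\in\Z^d$, define its \emph{position} and its \emph{defect} by
\[
p(a)=\sum_ja_je_j,\qquad \operatorname{def}(a)=\max_j\big|a_j-\langle p(a),v_j\rangle\big| .
\]

\subsection{Compatible points}

Call $a,b\in\Z^d$ \emph{compatible} if the non-zero coordinates of $a-b$, read in order, change sign at most once. By (T2), the lifts of any two vertices of a tiling are compatible. The converse is a theorem of Leclerc and Zelevinsky.

\begin{lemma}\label{lem:extend}
Let $\mathcal V\subset\Z^d$ be a finite set of pairwise compatible points. There is a lifted rhombic tiling of a convex polygon having all points of $\mathcal V$ among its vertices. In this tiling, two points of $\mathcal V$ differing by a unit vector are joined by an edge, and four points forming a unit square are the corners of a rhombus.
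\end{lemma}

\begin{proof}
For $\mathcal V\subset\{0,1\}^d$, compatibility is the strong separation of \cite{LZ98}. The maximal strongly separated families are exactly the vertex sets of the rhombic tilings of the polygon $\sum_j[0,1]e_j$; see \cite{LZ98,Eln97}.

In general, translate $\mathcal V$ into $\{0,\dots,N\}^d$. Replace each $e_j$ by $N$ distinct unit vectors close to it, and each coordinate $a_j$ by the word $1^{a_j}0^{N-a_j}$. The resulting points of $\{0,1\}^{dN}$ are pairwise compatible, so they are vertices of a tiling. Now let the new vectors tend to the $e_j$. The rhombi with both sides close to the same $e_j$ collapse to segments, and the others form the desired tiling.

By (T2), the graph distance between two vertices is the $\ell^1$ distance between their lifts. This gives the claim on edges. A cycle of four edges is crossed by only two tracks, so it encloses a single rhombus.
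\end{proof}

\begin{lemma}\label{lem:far}
There is $K$ such that any $a,b\in\Z^d$ with defects at most $r$ and with $|p(a)-p(b)|\ge Kr$ are compatible.
\end{lemma}

\begin{proof}
Let $z=p(a)-p(b)$. Then $|a_j-b_j-\langle z,v_j\rangle|\le2r$ for each $j$. Since $\det(v_i,v_j)>0$ for $i<j$, the sequence $(\langle z,v_j\rangle)_j$ changes sign at most once. We are done if all its terms exceed $2r$ in absolute value.

Otherwise, $z$ makes an angle $O(1/K)$ with the line orthogonal to some $v_j$. For $K$ large, all the other terms then exceed $2r$ in absolute value, with one sign for $i<j$ and the opposite sign for $i>j$. Whatever the sign of $a_j-b_j$, there is at most one change.
\end{proof}

\subsection{Transforming one tiling into another}

\begin{proposition}\label{prop:rounds}
There is $C_2$ such that the following holds for $1\le r\le R/C_2$. Let $\T,\T'$ be tilings whose vertices in $B(0,2R)$ have defects at most $r$. Then there are tilings $\T=\T_0,\T_1,\dots,\T_4$ such that
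\begin{itemize}
\item $\T_{k+1}$ is obtained from $\T_k$ by re-tiling finitely many disjoint Jordan domains of diameter at most $C_2r$;
\item $\T_4$ contains all the rhombi of $\T'$ that meet $B(0,R)$.
\end{itemize}
\end{proposition}

\begin{proof}
Set $r_k=C_3^kr$, with $C_3\ge1$ fixed below, and $\ell=4(Kr_4+4)$. Consider the squares of the grid $\ell\Z^2$ that meet $B(0,R)$. Split them into four classes according to the parities of their two coordinates. Squares of the same class are at distance at least $\ell$ from each other.

We construct $\T_k$ inductively, with two properties. Its vertices in $B(0,2R)$ have defects at most $r_k$. And it contains, with the same lifts, all rhombi of $\T'$ that meet a square of the first $k$ classes. Call these rhombi \emph{fixed}.

Let $Q$ be a square of class $k+1$. Take the union of the rhombi of $\T_k$ meeting the open $(Kr_k+2)$-neighbourhood of $Q$, and fill its holes. This is a Jordan domain $D$, contained in the $(Kr_k+4)$-neighbourhood of $Q$. The domains attached to different squares of the class are disjoint. They lie in $B(0,2R)$ if $C_2$ is large.

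Let $\mathcal V$ consist of the lifts of
\begin{itemize}
\item[(a)] the vertices of $\partial D$,
\item[(b)] the corners of the fixed rhombi contained in $D$,
\item[(c)] the corners of the rhombi of $\T'$ meeting $Q$.
\end{itemize}
The points in (a) and (b) are vertices of $\T_k$, and those in (b) and (c) are vertices of $\T'$. A point in (a) and a point in (c) have defects at most $r_k$ and are at distance at least $Kr_k$, so Lemma~\ref{lem:far} applies to them. Thus all pairs of points of $\mathcal V$ are compatible.

The tiling given by Lemma~\ref{lem:extend} contains the cycle $\partial D$, and so induces a tiling of $D$. This tiling contains the rhombi in (b) and (c). Use it to re-tile $D$, do the same for every square of the class, and call the result $\T_{k+1}$.

Each new vertex is within distance $Kr_k+6$ of a vertex in (c). Since lifts are Lipschitz, its defect is at most $C_3r_k$ for a suitable constant $C_3$. This completes the induction. All the domains have diameter at most $2\ell=O(r)$.
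\end{proof}

\subsection{Proof of Theorem~\ref{thm:univ}}

Let $\T$ be the tiling of $\G$. Since $z=\sum_jh_j(z)e_j$ at every vertex, we have $\sum_j\langle x,v_j\rangle e_j=x$ for all $x\in\R^2$.

\medskip\noindent\emph{A periodic approximation.}
For small $\sigma>0$, choose $v_j'\in\mathbb Q^2$ with $|v_j'-v_j|\le\sigma$. Choose real numbers $\gamma_j$ such that no three of the lines $\{x:\langle x,v_j'\rangle+\gamma_j=k\}$, $1\le j\le d$, $k\in\Z$, have a common point. By de Bruijn's construction \cite{dB81,dB86}, the points
\[
\big(\lfloor\langle x,v_j'\rangle+\gamma_j\rfloor\big)_{1\le j\le d},
\]
for $x$ off these lines, are the lifts of the vertices of a rhombic tiling $\T'$. Its isoradial graph $\G'$ is doubly periodic, because the $v'_j$ are rational.

The position of the point above is $x+O(\sigma|x|)+O(1)$. Hence, for all large $R$, the vertices of both $\T$ and $\T'$ in $B(0,2R)$ have defects at most $r:=C\sigma R$, where $C$ does not depend on $\sigma$.

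\medskip\noindent\emph{Choice of parameters.}
Fix $\eta\in(0,1)$ and write $n=1/\delta$. Let $R=Mn$, with $M=M(\eta)$ so large that \eqref{eq:mix} is at most $\eta$ for events in $B(0,2n/\eta)$ and boundary conditions on $B(0,R)$. This choice does not depend on $\sigma$. Then fix $\sigma=\sigma(\eta)$ so small that Proposition~\ref{prop:rounds} applies and $C_2r\le\eta n/100$. The graph $\G'$ now depends only on $\eta$.

\medskip\noindent\emph{The coupling.}
Sample $\omega_0$ from $\phi_\G$. Apply Lemma~\ref{lem:retile} to each domain of each round of Proposition~\ref{prop:rounds}, conditionally on the configuration outside a large finite region. We obtain a configuration $\omega_4$ on $\T_4$.

On the rhombi meeting $B(0,R)$, the law of $\omega_4$ is a mixture of random-cluster measures on $\G'$ with various boundary conditions. By the choice of $M$, we can couple it with a sample $\omega'$ of $\phi_{\G'}$ so that they agree on $B(0,2n/\eta)$ with probability at least $1-\eta$.

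The domains of a round are disjoint, so in each round a loop moves by at most $C_2r$, unless it is contained in one of them. Hence every loop of $\omega_0$ of diameter greater than $10C_2r$ is within $4C_2r$ of a loop of the same type in $\omega_4$, and conversely.

It remains to match the smaller loops. By finite energy, with probability tending to $1$ as $n\to\infty$, every disc of radius $\eta n/4$ centred in $B(0,n/\eta)$ contains an isolated primal vertex and an isolated dual vertex, in both $\omega_0$ and $\omega'$. The loops around such vertices match any loop of diameter at most $10C_2r$ to within $\eta n$.

After rescaling by $\delta$, we obtain
\[
\limsup_{\delta\to0}\dCN(\phi_{\delta\G},\phi_{\delta\G'})\le2\eta .
\]
By Theorem~\ref{thm:periodic}, $\dCN(\phi_{\delta\G'},\phi_{\delta\mathbb L})\to0$. Composing the couplings and letting $\eta\to0$ concludes the proof. \qed

\section{Consequences of Theorem~\ref{thm:RSW}}\label{sec:cons}

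The arguments of this section are standard once box crossing estimates are available. We give them to check that they use no periodicity.

\begin{proof}[Proof of Corollary~\ref{cor:crit}]
(i) Uniqueness was deduced from \eqref{eq:mix}. The upper bound follows from the dual circuits in dyadic annuli used there. For the lower bound, use FKG to combine open circuits in $O(\log n)$ dyadic annuli with open crossings joining consecutive circuits, and use finite energy near $x$. The same bounds hold for dual clusters.

(ii) For $\beta\le1$ there is no infinite cluster, by (i) and monotonicity in $\beta$.

Let $\beta\in[1,2]$. Let $A$ be the event that a given $2n\times n$ rectangle is crossed in the long direction. Let $D$ be a large disc around it, and $\phi_\beta$ the wired measure on $D$ with weights $\beta y_e$. The sharp threshold theorem of Graham and Grimmett \cite{GG11} gives
\[
\frac{d}{d\beta}\log\frac{\phi_\beta[A]}{1-\phi_\beta[A]}\ \ge\ c\log\frac1{2m},\qquad m=\max_e\big(\phi_\beta[A\mid e\text{ open}]-\phi_\beta[A\mid e\text{ closed}]\big),
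\]
where $c$ is uniform by finite energy.

To bound $m$, couple the two conditional measures monotonically, exploring the dual cluster of $e$ in the smaller configuration. The configurations agree away from this cluster. So $A$ can occur in one and not in the other only if the cluster has diameter at least $n/2$. For $\beta\ge1$, the dual of $\phi_\beta$ is dominated by the dual of $\phi_\G$. By (i) and finite energy, $m\le Cn^{-c}$.

Since $\phi_1[A]$ is bounded below by Theorem~\ref{thm:RSW}, integration gives
\[
1-\phi_\beta[A]\le Cn^{-c(\beta-1)} ,
\]
uniformly in $D$. The bound thus holds for the wired infinite-volume measure.

Apply it to the rectangles $[0,2^{k+1}]\times[0,2^k]$ for $k$ even and $[0,2^k]\times[0,2^{k+1}]$ for $k$ odd. For $\beta>1$, the Borel--Cantelli lemma shows that all but finitely many of them are crossed in the long direction. Consecutive crossings intersect, and so form an infinite cluster. The case $\beta>2$ follows by monotonicity.
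\end{proof}

\end{document}
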